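\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Meas}{Meas}

\begin{document}

\title[Anisotropic quantum harmonic oscillators]{Reducibility and KAM Tori for Anisotropic Quantum Harmonic Oscillators in Any Dimension}
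\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a KAM theorem for $T=-\Delta+\sum_{l=1}^d\nu_l^2x_l^2$ on $L^2(\R^d)$ that requires no gaps in the spectrum and no arithmetic condition on $\nu$. It shows that, in every dimension and for every $\nu$, the oscillator perturbed by a small smooth time quasi-periodic potential decaying like $|x|^{-\beta}$, $\beta>d-1$, is reducible for most forcing frequencies. A static potential of any size may be added. The Sobolev norms of solutions are then bounded and the Floquet spectrum is pure point. For incommensurate $\nu$ the differences of eigenvalues are dense in $\R$, and reducibility was known for perturbations that are polynomials of degree at most two. The same theorem gives linearly stable quasi-periodic solutions, with any number of frequencies, of the nonlinear Schr\"odinger equation in an incommensurate trap on $\R^d$, with a multiplicative potential as parameter.
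\end{abstract}

\maketitle

\section{Introduction and Main Results}
\subsection{Statement of the Results.}
Our first object is the equation
\begin{equation}\label{LS}
\ii\partial_tu=Tu+W(x)u+\e V(x,\omega t)u,\qquad T=-\Delta+\sum_{l=1}^d\nu_l^2x_l^2,\quad x\in\R^d.
\end{equation}
The trap frequencies $\nu_l>0$ are fixed and arbitrary, and the forcing frequency $\omega$ ranges over $\Pi=[0,2\pi)^n$. The potentials $W$ on $\R^d$ and $V$ on $\R^d\times\T^n$ are real and satisfy
\begin{equation}\label{decay}
|\partial_x^\alpha W(x)|+|\partial_x^\alpha\partial_\theta^{\alpha'}V(x,\theta)|\le C\la x\ra^{-\beta},\qquad |\alpha|,|\alpha'|\le s.
\end{equation}
The normalized Hermite functions $h_m$, $m\in\N^d$, are the eigenfunctions of $T$, with eigenvalues $\lambda_m=\sum_l\nu_l(2m_l+1)$. If some ratio $\nu_l/\nu_{l'}$ is irrational, the gaps of the spectrum tend to zero and the numbers $\lambda_m-\lambda_{m'}$ are dense in $\R$. We write $\cH^p=D(T^{p/2})$.

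\begin{Theorem}\label{main}
Let $n,d\ge1$, $\beta>d-1$ and $p\ge2$. There are $s\in\N$ and $c>0$, depending only on $n,d,\beta,p$, with the following property. Let $\nu\in(0,\infty)^d$ and let $W,V$ satisfy \eqref{decay}. For all small $\e>0$ there is a Borel set $\Pi_\e\subset\Pi$ with $\Meas(\Pi\setminus\Pi_\e)\le\e^c$ such that, for $\omega\in\Pi_\e$, a substitution $u=U(\omega t)v$ turns \eqref{LS} into an autonomous equation
$$\ii\partial_tv=(T+Z)v.$$
The operators $U(\theta)$ are unitary on $L^2(\R^d)$ and $Z$ is symmetric. For $0\le p'\le p$ we have $U^{\pm1}\in C^1(\T^n,\mathcal L(\cH^{p'}))$ and
$$\|U(\theta)^{\pm1}-1\|_{\mathcal L(\cH^{p'})}\le\e^c,\qquad \|Z-W\|_{\mathcal L(\cH^{p'+1},\cH^{p'})}\le\e^c.$$
\end{Theorem}

\begin{Corollary}\label{cor1}
For $\omega\in\Pi_\e$ and $0\le p'\le p$, every solution of \eqref{LS} with $u(0)\in\cH^{p'}$ is almost periodic in $\cH^{p'}$, and
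$$C^{-1}\|u(0)\|_{\cH^{p'}}\le\|u(t)\|_{\cH^{p'}}\le C\|u(0)\|_{\cH^{p'}},\qquad t\in\R.$$
\end{Corollary}

\begin{Corollary}\label{cor2}
For $\omega\in\Pi_\e$, the Floquet operator $-\ii\omega\cdot\partial_\theta+T+W+\e V$ on $L^2(\T^n\times\R^d)$ has pure point spectrum.
\end{Corollary}

Our second object is the nonlinear equation
\begin{equation}\label{NLS}
\ii\partial_tu=T_\xi u+\e|u|^{2\gamma}u,\qquad x\in\R^d,
\end{equation}
where $\gamma\ge1$ is an integer. For $\gamma=1$ it is the Gross--Pitaevskii equation. Fix any distinct $m^1,\dots,m^n\in\N^d$ and let $Q^a$ be the orthogonal projection on $h_{m^a}$. The operator $T_\xi$, $\xi\in\R^n$, is of one of two kinds.
\begin{itemize}
\item[(a)] The $\nu_l$ are rationally independent and $T_\xi=T+\sum_a\xi_aW_a(x)$. The $W_a$ are real Schwartz functions, constructed in Section \ref{S4} from $\nu$ and $m^1,\dots,m^n$.
\item[(b)] The $\nu_l$ are arbitrary and $T_\xi=T+\sum_a(\bar\xi_a+\xi_a)Q^a$. The $\bar\xi_a\ge0$ are any numbers for which the $\lambda_{m^a}+\bar\xi_a$ are simple eigenvalues of $T_0$.
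\end{itemize}
For small $\xi$, let $\varphi_a(\xi)$ be the eigenfunction of $T_\xi$ that continues $h_{m^a}$, normalized by $\la\varphi_a,h_{m^a}\ra=1$, and let $\omega^0_a(\xi)$ be its eigenvalue.

\begin{Theorem}\label{mainNLS}
Let $n,d,\gamma\ge1$ and $p\ge2$ be integers and let $T_\xi$ be as in {\rm(a)} or {\rm(b)}. There are a ball $\Xi\subset\R^n$ centered at $0$ and $c,\e_0>0$ with the following property. For $z\in[1,2]^n$ and $0<|\e|<\e_0$ there is $\Xi_\e\subset\Xi$ with $\Meas(\Xi\setminus\Xi_\e)\le|\e|^c$ such that for $\xi\in\Xi_\e$:

{\rm(i)} Equation \eqref{NLS} has a solution $u(\omega t,x)$ with rationally independent frequencies, $u\in C^p(\T^n,\cH^p)$, and
$$|\omega-\omega^0(\xi)|+\Big\|u-\sum_az_ae^{-\ii\theta_a}\varphi_a(\xi)\Big\|_{L^2(\T^n\times\R^d)}\le|\e|^c.$$

{\rm(ii)} This solution is linearly stable. A quasi-periodic change of variables, bounded together with its inverse on $\cH^{p'}\times\cH^{p'}$ for $0\le p'\le p$, reduces the linearized equation to $\ii\partial_tv=(H+B)v$. Here $H$ is self-adjoint with discrete spectrum, $B$ has rank at most $n$, and $B^2=HB=BH=0$.
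\end{Theorem}

The term $B$ is the usual shear along the torus. By scaling we obtain a statement about a fixed equation.

\begin{Corollary}\label{cor3}
For almost every $\xi\in\Xi$, the equation $\ii\partial_tu=T_\xi u\pm|u|^{2\gamma}u$ has nonzero, linearly stable quasi-periodic solutions with $n$ frequencies and arbitrarily small amplitude.
\end{Corollary}

\subsection{Related results.}
For $d=1$ the subject goes back to Combescure \cite{Com}. Quasi-periodic potentials were treated by W.-M. Wang \cite{Wang} with exponential decay, by Gr\'ebert and Thomann \cite{GT} with polynomial decay, and by Zhiguo Wang and Liang \cite{WL} with logarithmic decay. The paper \cite{WL} is our starting point. Later, decay was replaced by conditions on $\partial_xV$ in \cite{LW3} and in the work of Haus and Zhiqiang Wang \cite{HW}. Unbounded perturbations are studied in \cite{BG,Bam}.

For $d\ge2$, Eliasson and Kuksin \cite{EK0} proved reducibility on the torus, and Gr\'ebert and Paturel \cite{GP} proved it for the isotropic oscillator $\nu_1=\dots=\nu_d$. The latter result was extended to finitely differentiable potentials in \cite{LW1} and to logarithmic decay in \cite{LW2}. These proofs use that the distinct eigenvalues are uniformly separated.

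The closest result to Theorem \ref{main} is due to Bambusi, Gr\'ebert, Maspero and Robert \cite{BGMR1}. They allow arbitrary $\nu$, but the perturbation must be a polynomial of degree at most two in $(x,-\ii\nabla)$, so that the problem becomes finite dimensional. They point out that more general perturbations require further ideas. For pseudodifferential perturbations of the nonresonant oscillator, the same authors \cite{BGMR2} bound the growth of Sobolev norms by arbitrarily small powers of $t$. To our knowledge, Theorem \ref{main} is the first reducibility theorem for incommensurate oscillators with a general class of potentials. It is new already for $d=2$, $W=0$ and $V\in C_c^\infty$.

Dense differences of eigenvalues have been handled for some equations on tori \cite{BBHM,BLM,Mon}. There, pseudodifferential calculus first makes the perturbation smoothing, after which one can afford Melnikov conditions that lose derivatives. We keep this division of labour, but the first half needs another mechanism. Indeed, the $x$-derivatives of a potential gain no decay in momentum, and the harmonic flow exchanges position and momentum.

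For \eqref{NLS} with $d=1$, invariant tori were constructed in \cite{GT}, from which we take the idea of parameters dual to the functions $h_m^2$. The isotropic oscillator in higher dimension is considered in \cite{LQS}. For tori and spheres see \cite{Bou,EK,BB,GP2}. We know of no earlier KAM theorem for an incommensurate trap.

\begin{remark}
For $d=1$ the condition $\beta>d-1$ is the decay required in \cite{GT}. For $d=1$ and for isotropic traps, the papers \cite{WL,HW,LW2} need less decay and less regularity in $x$ than we do. We do not know whether $d-1$ is optimal for general $\nu$, and we do not treat \eqref{NLS} without parameters.
\end{remark}

\subsection{The main idea for proving Theorems \ref{main} and \ref{mainNLS}.}
Consider a rapidly decaying potential and a mode $m$ whose coordinates all have size $E$. The potential couples $m$ to the modes $m'$ with $|m-m'|\lesssim E^{1/2}$, through matrix elements of size $E^{-d/2}$. The divisors $\omega\cdot k+\lambda_m-\lambda_{m'}$ can be as small as $E^{-(d-1)/2}$, so it is too costly to bound them all by the smallest one. They depend only on $m-m'$, however, and they lie on about $E^{(d-1)/2}$ arithmetic progressions. For $k\ne0$ and most $\omega$, the sum of their reciprocals is therefore not much larger than $E^{(d-1)/2}$, for all these $m$ at once and whatever $\nu$ is. This gains almost $E^{-1/2}$. We impose the gain as a Melnikov condition on \emph{sums} of divisors, condition (M1) below.

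Three further points turn this into a proof. First, the terms with $k=0$ are never diagonalized. They are much larger than the divisors, but (M1) still lets us treat them by a Neumann series at high energy. As in \cite{GT,WL}, perturbations and generators are measured in different norms.

Second, at low energy we solve the homological equation in the eigenbasis of the normal form, which destroys localization along the energy shells. We therefore measure off-diagonal decay in a metric for which these shells have a small diameter.

Third, differentiating in $\omega$ would square the divisors and lose the gain. We run the iteration at each fixed $\omega$, and recover Lipschitz bounds for the eigenvalues afterwards by comparing two conjugacies.

\medskip
\noindent{\it Plan of the proof}. Section \ref{S2} states the abstract theorem. Section \ref{S3} contains the estimates on Hermite functions, and Section \ref{S4} deduces the results above. The iteration is carried out in Section \ref{S5} and the excluded parameters are estimated in Section \ref{S6}. Two auxiliary lemmas are proved in the Appendix.

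\medskip
\noindent{\it Notations}. We set $\N=\{0,1,\dots\}$ and $\la x\ra=(1+|x|^2)^{1/2}$. On $\R^n$ and $\Z^n$, $|\cdot|$ is the Euclidean norm and $(\mathbf e_a)$ is the standard basis. Functions of $x$ are identified with their Hermite coefficients, and operators with their matrices. Without a subscript, $\|\cdot\|$ is the $\ell^2$ norm or the corresponding operator norm. Fourier coefficients in $\theta$ are written $\hat A(k)$. We put $\cD=\cD_\omega=-\ii\omega\cdot\partial_\theta$ and $\ad N=[N,\cdot\,]$. Constants $C$ do not depend on $\e$, on $\omega$, or on the scale and step of the iteration. The letter $\tau$ stands for exponents that depend only on $n,d,\beta,\gamma$. Both may change from line to line.

\section{KAM Theorem}\label{S2}
\subsection{Norms.}
Decreasing $\beta$ if necessary, we assume $d-1<\beta<d$. For \eqref{NLS} we take $\beta=d-\frac12$. Put
$$\delta=\beta-d+1\in(0,1),\qquad q=10(n+d)/\delta.$$
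For $m,m'\in\N^d$ define
$$y(m)=(\sqrt{m_l+1})_{l\le d},\qquad r_m=\sqrt{1+\lambda_m},\qquad w_m=\prod_ly_l(m)^{-\beta/2d},$$
$$\rho(m,m')=|y(m)-y(m')|_\infty,$$
$$\dist(m,m')=|r_m-r_{m'}|+\min\big\{\rho(m,m'),\ |y(m)|_\infty^{1/q}+|y(m')|_\infty^{1/q}\big\}.$$
The function $|y|_\infty^{1/q}$ is $1$-Lipschitz for $\rho$, so $\dist$ satisfies the triangle inequality. Moreover $r_m$ is comparable to $|y(m)|_\infty$, and $\dist\le C\rho$. We write $R=\diag(r_m)$.

For $\mathbf c\in\{1,2,\dots\}^d$, the \emph{cube} $\mathbf c$ is the set of $m$ with $\mathbf c_l\le y_l(m)<\mathbf c_l+1$ for all $l$. It has $\prod_l(2\mathbf c_l+1)$ elements, and so
\begin{equation}\label{cube}
\sum_{m\in\mathbf c}w_m^2\le3^d|\mathbf c|_\infty^{1-\delta},\qquad \sum_{m\in\mathbf c}\frac{w_m^2}{r_m}\le C.
\end{equation}
For $K\ge1$, matrices $A(\theta),F(\theta)$ and vectors $v(\theta)$, set
\begin{align*}
|A|_K&=\sum_ke^{|k|/K}\sup_{i,j}\frac{|\hat A_{ij}(k)|}{w_iw_j}e^{\dist(i,j)/K},\\
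\|F\|_K&=\sum_ke^{|k|/K}\max\big\{\mathfrak s_K(\hat F(k)),\mathfrak s_K(\hat F(k)^*)\big\},\\
[v]_K&=\sum_ke^{|k|/K}\|e^{R/K}\hat v(k)\|,
\end{align*}
where $\mathfrak s_K(F)=\sup_i\sum_j|F_{ij}|\,w_jw_i^{-1}e^{\dist(i,j)/K}$. These norms decrease as $K$ grows. We also use the spaces $X^s$ with
$$\|v\|_{X^s}^2=\sum_{k,i}(|k|+r_i)^{2s}|\hat v_i(k)|^2.$$
For integer $s$ this norm is equivalent to $\|v\|_{H^s(\T^n\times\R^d)}+\|\la x\ra^sv\|_{L^2}$. Thus for integers $s\ge s_0:=n+d$, the space $X^s$ is an algebra embedded in $L^\infty$.

\begin{lemma}\label{norms}
{\rm(i)} We have $\|FG\|_K\le\|F\|_K\|G\|_K$ and $[Fv]_K\le\|F\|_K[v]_K$. Both $|FA|_K$ and $|AF|_K$ are at most $\|F\|_K|A|_K$. If $\phi$ is a real $1/K$-Lipschitz function, then $\|e^{\phi(R)}F(\theta)e^{-\phi(R)}\|\le\|F\|_K$.

{\rm(ii)} $\|R^{-1}A\|_{2K}+\|AR^{-1}\|_{2K}\le CK^\tau|A|_K$ and $[Av]_{2K}\le CK^\tau|A|_K[v]_K$.

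{\rm(iii)} For $s\ge0$, $\|v\|_{X^s}\le C_sK^s[v]_K$. The norms of $F$ on $X^s$, and of $F(\theta)$ and $\partial_\theta F(\theta)$ on $\cH^s$, are at most $C_sK^{s+1}\|F\|_K$.
\end{lemma}
The proof is in the Appendix.

\subsection{KAM theorem.}
The first assumption concerns the linear problem and the second the nonlinear one.

\medskip
\noindent{\bf Assumption $\mathcal A$.} The matrices $W$ and $V(\theta)$ are Hermitian, and
$$|W_{ij}|+\la k\ra^s|\hat V_{ij}(k)|\le Cw_iw_j(1+\rho(i,j))^{-s}.$$

\noindent{\bf Assumption $\mathcal B$.} $T_\xi=T+G_0+\sum_{a=1}^n\xi_aG_a$, where:

\noindent{\bf(B1)} $G_0,\dots,G_n$ are real, symmetric and bounded on $\ell^2$, and $|G_a|_{K_*}<\infty$ for some $K_*\ge1$.

\noindent{\bf(B2)} $T_0>0$, and each $h_{m^a}$ is an eigenvector of $T_0$ with a simple eigenvalue.

\noindent{\bf(B3)} For $1\le a\le n$ we have $G_a=Q^a+[T_0,S_a]+E_a$, where $S_a$ is bounded on $L^2$ and on $\cH^2$, and $\|E_a\|\le1/(100n)$.

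\begin{Theorem}[KAM]\label{KAM}
Let $\nu\in(0,\infty)^d$.

{\rm(I)} If Assumption $\mathcal A$ holds with $s=s(n,d,\beta,p)$ large enough, then the conclusions of Theorem \ref{main} hold for $\ii\dot u=(T+W+\e V(\omega t))u$.

{\rm(II)} If Assumption $\mathcal B$ holds, then the conclusions of Theorem \ref{mainNLS} hold for \eqref{NLS}.
\end{Theorem}

\section{Estimates on eigenfunctions and matrix elements}\label{S3}

\begin{lemma}\label{weighted}
$\int_{\R^d}\la x\ra^{-\beta}h_m^2\,dx\le Cw_m^2$.
\end{lemma}
\begin{proof}
We have $h_m(x)=\prod_l\nu_l^{1/4}\mathsf h_{m_l}(\sqrt{\nu_l}x_l)$, where $-\mathsf h_j''+x^2\mathsf h_j=(2j+1)\mathsf h_j$. The function $\mathsf h_j'^2+(2j+1-x^2)\mathsf h_j^2$ has derivative $-2x\mathsf h_j^2$, so it is largest at $0$. Its value there is at most $C\sqrt{j+1}$, because
$$\mathsf h_{2j}(0)^2=\pi^{-1/2}4^{-j}\tbinom{2j}{j},\qquad \mathsf h_{2j+1}'(0)^2=(4j+2)\mathsf h_{2j}(0)^2.$$
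Hence $\mathsf h_j^2\le C(j+1)^{-1/2}$ on the interval $x^2\le(j+1)/2$. We use this on the interval and $\|\mathsf h_j\|=1$ outside it. As $\beta/d<1$, we get $\int\la x\ra^{-\beta/d}\mathsf h_j^2\le C(j+1)^{-\beta/2d}$. Finally $\la x\ra^{-\beta}\le\prod_l\la x_l\ra^{-\beta/d}$.
\end{proof}

\begin{lemma}\label{elements}
Let $f_{mm'}=\int fh_mh_{m'}$ and $\rho=\rho(m,m')$. For every integer $0\le j\le\rho$,
$$|f_{mm'}|\le C^{j+1}\rho^{-j}\,w_mw_{m'}\max_l\sup_x\la x\ra^\beta|\partial_l^jf(x)|,$$
with $\rho^0=1$ and $C$ independent of $j$.
\end{lemma}
\begin{proof}
For $j=0$ use Lemma \ref{weighted} and the Cauchy--Schwarz inequality. For $j\ge1$ choose $l$ with $|y_l(m)-y_l(m')|=\rho$. The annihilation operator $\mathsf a=(\nu_lx_l+\partial_l)/\sqrt{2\nu_l}$ satisfies $\sqrt{2\nu_l}\,[\mathsf a\mathsf a^*,f]=(\partial_lf)\mathsf a^*-\mathsf a(\partial_lf)$. Taking matrix elements, as is done for $d=1$ in \cite{LW3,HW}, we find
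$$\sqrt{2\nu_l}\,\big(y_l(m)^2-y_l(m')^2\big)f_{mm'}=y_l(m')(\partial_lf)_{m,m'+\mathbf e_l}-y_l(m)(\partial_lf)_{m+\mathbf e_l,m'}.$$
Therefore
$$|y_l(m)-y_l(m')|\,|f_{mm'}|\le C\max\big\{|(\partial_lf)_{m,m'+\mathbf e_l}|,|(\partial_lf)_{m+\mathbf e_l,m'}|\big\}.$$
Apply this $j$ times. Each shift decreases $w$ and changes $y_l$ by less than $1/2$, so the factor on the left stays above $\rho/2$. The case $j=0$, applied to $\partial_l^jf$, finishes the proof.
\end{proof}

\begin{lemma}\label{products}
Let $f=u_1\cdots u_j$ be a product of $2\le j\le2\gamma+1$ functions of $(\theta,x)$. Viewing $f$ first as a multiplication operator and then as a vector, we have
$$|f|_{CK}+[f]_{CK}\le CK^\tau[u_1]_K\cdots[u_j]_K.$$
\end{lemma}
\begin{proof}
The norm
$$\mathfrak a_K(f)=\sum_ke^{|k|/K}\sum_\alpha\frac{K^{-|\alpha|}}{\alpha!}\sup_x\la x\ra^d|\partial_x^\alpha\hat f(k,x)|$$
is submultiplicative by Leibniz's rule. In Lemma \ref{elements} take $j=\lfloor\rho/(C'K)\rfloor$ with $C'$ large. Then $C^j\rho^{-j}j!K^j\le e^{-j}$. Since $\dist\le C\rho$, it follows that
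\begin{equation}\label{analytic}
|f|_{CK}\le C\,\mathfrak a_K(f).
\end{equation}
Next put $e=|\alpha|+2d$. Writing $x_l$ and $\partial_l$ in terms of creation and annihilation operators, and using Sobolev's embedding, we get
$$\sup_x\la x\ra^d|\partial^\alpha h_m|\le C^e(r_m+e)^e\le(CK)^e\alpha!\,\exp(r_m/2K).$$
Also $\sum_m|u_m|\exp(r_m/2K)\le CK^d\|\exp(R/K)u\|$. Hence $\mathfrak a_{CK}(u)\le CK^{3d}[u]_K$, and \eqref{analytic} gives the operator bound. The vector bound follows by applying Lemma \ref{norms}(ii) to the operator $u_1\cdots u_{j-1}$ and the vector $u_j$.
\end{proof}

\section{Application to quantum harmonic oscillators}\label{S4}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{elements} to $W$ and to $\hat V(k)$, with $j=s$ if $\rho\ge s$ and $j=0$ otherwise. By \eqref{decay}, Assumption $\mathcal A$ holds, and Theorem \ref{KAM}(I) applies.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
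The operator $Z$ maps $\cH^{p'+1}$ to $\cH^{p'}$. So for large $C$, the operator $T+Z+C$ is positive and self-adjoint, has compact resolvent, and is an isomorphism $\cH^{p'+2}\to\cH^{p'}$ for $0\le p'\le p$. By iteration and interpolation, $\|(T+Z+C)^{p'/2}v\|$ is an equivalent norm on $\cH^{p'}$. The reduced flow preserves this norm, and the eigenfunction expansion of $v(t)$ converges in it uniformly in $t$. This proves Corollary \ref{cor1}. If $(\psi_a)$ is an orthonormal eigenbasis of $T+Z$, the functions $e^{\ii k\cdot\theta}U(\theta)\psi_a$ form an eigenbasis of the Floquet operator.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainNLS}]
We check Assumption $\mathcal B$. In case (b) it holds with $S_a=E_a=0$. In case (a) we take $G_0=0$, and (B2) holds because the spectrum of $T$ is simple. It remains to construct $G_a=W_a$.

With $\mathsf L_j$ the Laguerre polynomials, the classical formula
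$$\mathsf l_j(\eta):=\int_\R e^{\ii\eta x}\mathsf h_j(x)^2dx=e^{-\eta^2/4}\mathsf L_j(\eta^2/2)$$
gives $|\mathsf l_j|\le1$ and $\frac12\int_\R\mathsf l_j\mathsf l_{j'}|\eta|\,d\eta=\delta_{jj'}$. Choose a real even $f_a\in C_c^\infty(\R^d)$ within $1/(200n)$ of $\prod_l\frac12|\eta_l|\mathsf l_{m^a_l}(\eta_l)$ in $L^1$, and set
$$W_a(x)=\int f_a(\eta)\exp\Big(\ii\sum_l\sqrt{\nu_l}x_l\eta_l\Big)d\eta.$$
This is a real Schwartz function with $\la x\ra^d|\partial^\alpha W_a|\le C^{|\alpha|+1}$, so \eqref{analytic} gives (B1). Moreover
\begin{equation}\label{dual}
|(W_a)_{mm}-\delta_{mm^a}|\le1/(200n)\qquad\text{for all }m.
\end{equation}

For $0<\varrho\le1$ let $W_a^\varrho=\varrho\int_0^\infty e^{-\varrho t}e^{\ii tT}W_ae^{-\ii tT}dt$. This bounded operator has entries $(W_a)_{mm'}\,\varrho/(\varrho-\ii(\lambda_m-\lambda_{m'}))$. With $S_a=-\ii\varrho^{-1}W_a^\varrho$ we have $W_a=W_a^\varrho+[T,S_a]$. In particular $S_a$ is bounded on $L^2$ and on $\cH^2$. By \eqref{dual}, (B3) follows if the off-diagonal part of $W_a^\varrho$ tends to zero in norm as $\varrho\to0$. By Lemma \ref{elements} and Schur's test with the vector $(w_m)$, that norm is at most
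$$C\sup_m\sum_{m'\ne m}\frac{w_{m'}^2}{(1+\rho(m,m'))^{d+1}}\cdot\frac{\varrho}{|\varrho-\ii(\lambda_m-\lambda_{m'})|}.$$
The last factor is at most $\la\lambda_m-\lambda_{m'}\ra^{-1}$. Summing first along the longest side of a cube, we get
$$\sum_{m'\in\mathbf c}w_{m'}^2\la\lambda_m-\lambda_{m'}\ra^{-1}\le C|\mathbf c|_\infty^{-\delta}\ln(2|\mathbf c|_\infty).$$
Hence the sum over $m'\neq m$ tends to $0$ as $m\to\infty$, uniformly in $\varrho$. For each fixed $m$ it tends to $0$ with $\varrho$, by dominated convergence and the simplicity of the spectrum. This proves (B3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
By the Borel--Cantelli lemma, almost every $\xi$ lies in $\Xi_\e$ for $\e=\pm2^{-j}$ and all large $j$. Multiply the corresponding solutions by $|\e|^{1/2\gamma}$.
\end{proof}

\section{Proof of KAM Theorem}\label{S5}
We prove the two parts together and call them Case I and Case II. In Case II the frequency $\omega$ is prescribed and $\xi$ is an unknown, as in Moser's method of modifying terms \cite{Mos}.

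\subsection{Normal forms.}
In Case I the index set is $\N^d$, and we put $\sigma=Q_+=1$ and $Q_-=Q_0=0$.

In Case II the unknown is $\zeta=(\zeta_+,\zeta_-)=(u,\bar u)$ and the index set is $\N^d\times\{\pm\}$. The quantities $\lambda,y,r,w$ ignore the sign, operators on $L^2(\R^d)$ act on each component, and Lemma \ref{norms} is unchanged. Let $\sigma=\diag(\sigma_i)$ be the matrix of signs. Let $Q_0$ be the projection on the \emph{tangential} indices $(m^a,\pm)$, and $Q_\pm$ the projections on the remaining, \emph{normal}, indices of each sign. We have to solve
$$\cE(\zeta,\xi):=\cD\zeta+\sigma T_\xi\zeta+\e\sigma g(\zeta)=0,\qquad g(\zeta)=(\zeta_+\zeta_-)^\gamma\zeta.$$
A vector or matrix is called \emph{real} if its Fourier coefficients have real entries. Put $(\cJ v)_\pm(\theta)=v_\mp(-\theta)$. A vector is \emph{even} or \emph{odd} if $\cJ v=\pm v$, and a matrix is even or odd if $\cJ A\cJ=\pm A$. Both $\cD$ and $\sigma$ are odd. If $\zeta$ is real and even, then $\zeta_-=\overline{\zeta_+}$, and $\cE(\zeta,\xi)$ is real and odd.

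Put $A^\dagger(\theta)=\sigma A(\theta)^*\sigma$. We call $A$ \emph{admissible} if $A^\dagger=A$ and, in Case II, $A$ is real and odd. We call $F$ a \emph{generator} if $F^\dagger=-F$ and, in Case II, $F$ is real and even. Conjugation by $e^F$ preserves admissibility, and so does the map
$$P\mapsto P^\natural=Q_+\hat P(0)Q_++Q_-\hat P(0)Q_-+Q_0\hat P(0)Q_0.$$

Let $\Lambda=\sigma T=\diag(\Lambda_i)$, and let $M\ge1$ be a constant to be fixed in Section \ref{setup}. A \emph{normal form at scale $K$} is a constant admissible matrix $N=\Lambda+Z$ that commutes with $Q_0,Q_\pm$ and satisfies
\begin{equation}\label{size}
|Z|_K+\|R^{-1}Z\|_K\le M.
\end{equation}
We write $N=H+B$ with $B=Q_0N$. In Case II we also require that $\sigma H\ge M^{-1}$ on the normal indices, and that $B$ vanish on constant odd vectors. Since $B$ maps even vectors to odd ones, $B^2=0$. Clearly $HB=BH=0$.

By admissibility $\|ZR^{-1}\|_K\le M$. So $H$ is self-adjoint on the domain of $T$ and has compact resolvent. Choose an orthonormal eigenbasis $H\psi_a=\mu_a\psi_a$ made of vectors in the ranges of $Q_\pm$ and of the tangential coordinate vectors. Put $\hat r_a=\sqrt{1+|\mu_a|}$.

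\begin{lemma}\label{eigen}
Let $\|R^{-1}Z\|_K\le M$ and $(\Lambda+Z)\psi=\mu\psi$, with $\mu\in\R$ and $\|\psi\|=1$. Then, with $\hat r=\sqrt{1+|\mu|}$, we have $\|e^{|R-\hat r|/K}\psi\|\le2e^{2M}$. For a normal form at scale $K$ and $x\ge1$,
$$|\psi_a(i)|\le Ce^{-|r_i-\hat r_a|/K},\qquad \#\{a:\hat r_a\le x\}\le Cx^{2d}.$$
\end{lemma}
\begin{proof}
We use the Combes--Thomas argument \cite{CT}. Let $\chi$ be the projection on the indices with $|r_i-\hat r|\ge2M$. There $|\Lambda_i-\mu|\ge|r_i^2-\hat r^2|\ge2Mr_i$. For bounded $1/K$-Lipschitz $\phi$, the eigenvalue equation and Lemma \ref{norms}(i) give $\|\chi e^{\phi(R)}\psi\|\le\frac12\|e^{\phi(R)}\psi\|$. Take $\phi(r)=\min\{|r-\hat r|/K,j\}$ and let $j\to\infty$ to get the first claim. It applies to the normal $\psi_a$, and the tangential ones are trivial. With $\phi=0$ we see that each normal $\psi_a$ with $\hat r_a\le x$ has at least $3/4$ of its mass on $\{r_i\le x+2M\}$. Bessel's inequality gives the count.
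\end{proof}

\subsection{The linearized equation.}
To a large scale $K$ we attach
$$K'=K^{9/8},\qquad L=K^{5/4},\qquad K^+=K^{3/2}.$$
Let $\tau_1=n+6qd+1$. We say that $\omega$ is \emph{nonresonant} for $(N,K)$ if, for all $0<|k|\le L$,
\begin{align}
\sum_{m':\,\rho(m,m')\le L}\frac{w_{m'}^2}{|\omega\cdot k+\lambda_m-\lambda_{m'}|}&\le\frac1L&&\text{whenever }|y(m)|_\infty\ge L^q,\tag{M1}\\
|\omega\cdot k+\mu_a-\mu_b|&\ge L^{-\tau_1}&&\text{whenever }|\mu_a|,|\mu_b|\le L^{3q}.\tag{M2}
\end{align}
Throughout, $\omega$ stays in a fixed bounded set.

\begin{lemma}\label{homological}
Let $K$ be large, $N$ a normal form at scale $K$, $\omega$ nonresonant for $(N,K)$, and $P$ admissible. There are a generator $F$ and an admissible $E$ such that
\begin{equation}\label{homo}
[\cD+N,F]+P=P^\natural+E,
\end{equation}
$$\|F\|_{K^+}\le K^\tau|P|_{K'},\qquad |E|_{K^+}\le\exp(-K^{1/10})|P|_{K'}.$$
\end{lemma}
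\begin{proof}
The modes $|k|>L$ of $P$ are put in $E$. They gain a factor $e^{-L/2K'}$ when $K'$ is replaced by $K^+$, and $L/K'=K^{1/8}$. Now fix $|k|\le L$ and let $t=\omega\cdot k$. Let $A$ be the $k$-th coefficient of $P-P^\natural$, normalized so that $|A|_{K'}=1$. We solve $(t+\ad N)X=A$ up to an error of size $K^\tau e^{-L/2K'}$, and take $\hat F(k)=-X$. For $k=0$ we work among matrices whose three diagonal blocks vanish. All operations below preserve this property.

\emph{Step 1: high modes.} Let
$$\cR=\{(i,j):\rho(i,j)\le L,\ |y(i)|_\infty\ge L^q,\ |y(j)|_\infty\ge L^q\}.$$
No tangential index occurs in $\cR$. Define $(\Gamma G)_{ij}=G_{ij}/(t+\Lambda_i-\Lambda_j)$ on $\cR$ and $0$ elsewhere. For $k=0$ only entries with $\sigma_i\ne\sigma_j$ are involved. We claim that
\begin{equation}\label{gain}
\|\Gamma G\|_{K'}\le2L^{-1}|G|_{K'}.
\end{equation}
The weighted sum over row $i$ is at most
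$$|G|_{K'}\sum_{j:\,(i,j)\in\cR}\frac{w_j^2}{|t+\Lambda_i-\Lambda_j|}.$$
In this sum the terms with $\sigma_j=\sigma_i$ contribute at most $1/L$, by (M1) for $k$ or $-k$. If $\sigma_j\ne\sigma_i$, the divisor is at least $C^{-1}L^qr_j$, so by \eqref{cube} these terms contribute at most $CL^{d-q}\le1/L$. The columns are treated in the same way, and \eqref{gain} follows.

By \eqref{size} and Lemma \ref{norms}(i), $|[Z,\Gamma G]|_{K'}\le4ML^{-1}|G|_{K'}$. Hence the equation $G+[Z,\Gamma G]=A$ has a solution with $|G|_{K'}\le2$. For $X_1=\Gamma G$ we get $\|X_1\|_{K'}\le1$ and
$$(t+\ad N)X_1=A-\mathbf 1_{\cR^c}G.$$
Let $G^{\rm low}$ be the part of $\mathbf 1_{\cR^c}G$ with $r_i,r_j\le L^{q+1}$. For any other pair in $\cR^c$ we have, say, $|y(i)|_\infty\ge2L^q$. Then $\rho(i,j)>L$, since otherwise $(i,j)\in\cR$. Therefore $\dist(i,j)\ge L$. These entries have $|\cdot|_{K^+}$ norm at most $2e^{-L/2K'}$ and go into the error.

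\emph{Step 2: an estimate in the eigenbasis.} The function
$$\vartheta(x,x')=\max\{|x-x'|,\ x-L^{q+1},\ x'-L^{q+1}\}$$
is $1$-Lipschitz in each variable. Put $\vartheta_{ab}=\vartheta(\hat r_a,\hat r_b)$. We claim that for $X=\sum x_{ab}\psi_a\psi_b^*$,
\begin{equation}\label{back}
|x_{ab}|\le e^{-\vartheta_{ab}/2K'}\ \text{ for all }a,b\quad\Longrightarrow\quad|X|_{K^+}+\|X\|_{K^+}\le K^\tau.
\end{equation}
By Lemma \ref{eigen} and the Lipschitz property,
$$|x_{ab}\psi_a(i)\psi_b(j)|\le Ce^{-\vartheta_{ab}/4K'}e^{-\vartheta(r_i,r_j)/4K'}.$$
The count in Lemma \ref{eigen} gives $\sum_{a,b}e^{-\vartheta_{ab}/4K'}\le K^\tau$. Since $L^{1+1/q}\le K^+$, the definition of $\dist$ gives
$$\dist(i,j)\le|r_i-r_j|+C\big(r_i^{1/q}+r_j^{1/q}\big)\le C\big(K^++\vartheta(r_i,r_j)\big).$$
Each norm in \eqref{back} is thus bounded by
$$\sum_{i,j}\frac{|X_{ij}|}{w_iw_j}e^{\dist(i,j)/K^+}\le K^\tau\sum_{i,j}(r_ir_j)^de^{-\vartheta(r_i,r_j)/8K'},$$
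which is at most a fixed power of $K$. This proves \eqref{back}.

\emph{Step 3: low modes.} The matrix $G^{\rm low}$ has at most $K^\tau$ nonzero entries, and they are bounded by $2e^{-\vartheta(r_i,r_j)/K'}$. By Lemma \ref{eigen}, its coefficients in the eigenbasis satisfy
\begin{equation}\label{coef}
|g_{ab}|\le K^\tau e^{-\vartheta_{ab}/K'}.
\end{equation}
If $|\mu_a|$ or $|\mu_b|$ exceeds $L^{3q}$, then $\vartheta_{ab}\ge L$. By \eqref{back}, the sum of these terms has $|\cdot|_{K^+}$ norm at most $K^\tau e^{-L/2K'}$ and goes into the error. Let $G'$ be the sum of the other terms.

On matrices of the form of $G'$, the operator $t+\ad H$ is diagonal. Its eigenvalues have modulus at least $L^{-\tau_1}$: this is (M2) if $k\ne0$, and follows from $\sigma H\ge M^{-1}$ if $k=0$. The operator $\ad B$ commutes with it and $(\ad B)^3=0$. Thus
$$X_2=\sum_{j=0}^2(-\ad B)^j(t+\ad H)^{-j-1}G'$$
solves $(t+\ad N)X_2=G'$. We have $\|B\|\le C$, and $B$ only mixes tangential eigenvectors, all of which have $\hat r_a=1$. So the coefficients of $X_2$ satisfy a bound of the form \eqref{coef}, and $\|X_2\|_{K^+}\le K^\tau$ by \eqref{back}. We take $X=X_1+X_2$ and sum over $k$.

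\emph{Step 4: symmetries.} The map $(F,E)\mapsto(-F^\dagger,E^\dagger)$ preserves \eqref{homo} and the norms. In Case II the same holds for complex conjugation of the Fourier coefficients and for $(F,E)\mapsto(\cJ F\cJ,-\cJ E\cJ)$. These involutions commute, and we average over the group they generate.
\end{proof}

\begin{Corollary}\label{reduce}
If moreover $|P|_{K'}$ is so small that $\|F\|_{K^+}\le1$, then
$$e^{-F}(\cD+N+P)e^F=\cD+N+P^\natural+P',$$
where $P'$ is admissible and $|P'|_{K^+}\le K^\tau|P|_{K'}^2+\exp(-K^{1/10})|P|_{K'}$.
\end{Corollary}
\begin{proof}
By Lemma \ref{norms}, all these operators act continuously on $\bigcap_sX^s$. With $A=P^\natural+E-P=[\cD+N,F]$ we have
$$P'=E+(e^{-F}Pe^F-P)+\int_0^1(e^{-tF}Ae^{tF}-A)\,dt.$$
Now apply Lemma \ref{norms}(i).
\end{proof}

\subsection{Setting up the iteration.}\label{setup}
Let $\kappa$ be a multiple of $4$, large in terms of $n,d,p$ and of the finitely many exponents $\tau$ in Sections \ref{S5} and \ref{S6}. None of these exponents depends on $\kappa$. Put
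$$s_*=\kappa/4,\qquad s=2\kappa+n+1,\qquad K_0=|\e|^{-1/2\kappa},\qquad K_{\ell+1}=K_\ell^{3/2},$$
and define $K_\ell'$ and $L_\ell$ from $K_\ell$ as above. We take $\e$ small, so that $K_0$ is large.

\emph{Case I.} Let $A_\ell-T$ be the truncation of $W+\e V$ to $|k|+\dist(i,j)\le K_\ell$. Assumption $\mathcal A$ gives
\begin{equation}\label{dA1}
|A_{\ell+1}-A_\ell|_{K_{\ell+1}}\le CK_\ell^{-2\kappa}.
\end{equation}
Take $U_0=1$, and let $Z_0$ and $P_0$ be the truncations of $W$ and $\e V$ at $K_0$. By \eqref{cube},
$$\sup_i\sum_jw_j^2(r_i^{-1}+r_j^{-1})(1+\rho(i,j))^{-d-2}\le C.$$
So $N_0=T+Z_0$ satisfies \eqref{size} with $M/2$ in place of $M$, for some $M$ independent of $\e$. The same sum and Schur's test show that $WR^{-1}$ is bounded on $\cH^{p'}$ for $0\le p'\le p$, and that $(W-Z_0)R^{-1}$ has norm at most $K_0^{-1}$ there. Also $|P_0|_{K_0}\le C\e$. For later use put $\Theta=1$ and $\xi_*=0$.

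\emph{Case II.} By (B2), $\omega^0_a(\xi)$ and $\varphi_a(\xi)\in\cH^2$ are analytic near $\xi=0$. By (B3),
\begin{equation}\label{twist}
\partial_{\xi_a}\omega_b^0(0)=(G_a)_{m^bm^b},\qquad|(G_a)_{m^bm^b}-\delta_{ab}|\le1/(100n).
\end{equation}
Take $\xi_*>0$ small and independent of $\e$. On $|\xi|\le3\xi_*$ we then have $T_\xi\ge C^{-1}$, and $\omega^0-{\rm id}$ is $\frac12$-Lipschitz. Put
$$\Pi=\omega^0(\{|\xi|<2\xi_*\}),\qquad\Xi=\{|\xi|<\xi_*\}.$$
For $b\in\R^n$ let $\iota b$ be the constant even tangential vector with entries $b_a$ at $(m^a,\pm)$. For a real vector $v$ define $\pi v,\fn v\in\R^n$ by
$$(\pi v)_a=\hat v_{(m^a,+)}(0),\qquad(\fn v)_a=\hat v_{(m^a,+)}(-\mathbf e_a).$$
We shall construct approximate solutions $(\zeta_\ell,\xi_\ell)$, and we put
$$\cE_\ell=\cE(\zeta_\ell,\xi_\ell),\qquad A_\ell=\sigma\big(T_{\xi_\ell}+\e g'(\zeta_\ell)\big).$$
The matrix $A_\ell$ is admissible when $\zeta_\ell$ is real and even.

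Given $\omega\in\Pi$, define $\xi_0$ by $\omega^0(\xi_0)=\omega$. Let $\zeta_0=(u_0,\bar u_0)$ with $u_0=\sum_az_ae^{-\ii\theta_a}\varphi_a(\xi_0)$. The unit vectors $\phi_a=\varphi_a/\|\varphi_a\|$ satisfy $[\phi_a]_{2K_*}\le C$ by Lemma \ref{eigen}. Let $\mathsf R_v$ denote the reflection in $v^\perp$. Starting from $O^0=1$, put
$$O^a=\mathsf R_{v+\phi_a}\mathsf R_vO^{a-1},\qquad v=O^{a-1}h_{m^a}.$$
Then $O=O^n$ is orthogonal, $Oh_{m^a}=\phi_a(\xi_0)$ for all $a$, and $\|O-1\|\le C\xi_*$. Let $\Theta(\theta)$ be diagonal, with entries $e^{\mp\ii\theta_a}$ at $(m^a,\pm)$ and $1$ elsewhere. With $U_0=O\Theta$ we have $U_0^{-1}(\cD+A_0)U_0=\cD+N_0+P_0$, where
$$N_0=\sigma O^*T_{\xi_0}O(1-Q_0),\qquad P_0=\e U_0^{-1}\sigma g'(\zeta_0)U_0.$$
Both $O-1$ and $N_0-\sigma T_{\xi_0}$ are sums of a bounded number of matrices $v_1v_2^*$ with $[v_1]_C+[v_2]_C\le C$. So $\|U_0^{\pm1}\|_{K}$ and $|N_0-\Lambda|_K$ are bounded at a fixed scale $K$. Moreover $B_0=0$, and $\sigma N_0\ge C^{-1}R^2$ on the normal indices. Hence we can fix $M$, independent of $\e$, such that $N_0$ satisfies \eqref{size} with $M/2$, and $\sigma N_0\ge2M^{-1}R^2$ on the normal indices. Finally $\cE_0=\e\sigma g(\zeta_0)$, and Lemma \ref{products} gives $[\cE_0]_{K_0}+|P_0|_{K_0}\le C|\e|$.

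\medskip
In both cases the following holds for $\ell=0$. Statements about $\zeta$ and $\xi$ concern Case II only.

\smallskip
\noindent$({\rm H}_\ell)$ \emph{There are generators $F_j$ for $j<\ell$, a normal form $N_\ell$ at scale $K_\ell$ and an admissible $P_\ell$ such that $U_\ell=U_0e^{F_0}\cdots e^{F_{\ell-1}}$ satisfies}
\begin{equation}\label{conj}
U_\ell^{-1}(\cD+A_\ell)U_\ell=\cD+N_\ell+P_\ell,\qquad|P_\ell|_{K_\ell}\le K_\ell^{-\kappa}.
\end{equation}
\emph{The vector $\zeta_\ell$ is real and even, $\fn\zeta_\ell=z$, and $[\cE_\ell]_{K_\ell}\le K_\ell^{-\kappa}$. For $j<\ell$,}
\begin{equation}\label{incr}
\|F_j\|_{K_{j+1}}+|N_{j+1}-N_j|_{K_j'}+[\zeta_{j+1}-\zeta_j]_{K_{j+1}}+|\xi_{j+1}-\xi_j|\le K_j^{-9\kappa/10}.
\end{equation}

We record what follows from \eqref{incr} and Lemma \ref{norms}. Since $\frac32\cdot\frac14-\frac9{10}<-\frac12$, for $0\le s'\le s_*$ we have
\begin{equation}\label{sob}
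\|e^{\pm F_j}-1\|_{(s')}+\|(N_{j+1}-N_j)R^{-1}\|_{(s')}+\|\zeta_{j+1}-\zeta_j\|_{X^{s'}}\le K_j^{-\kappa/2}.
\end{equation}
Here $\|\cdot\|_{(s')}$ is the sum of the norms in $\mathcal L(X^{s'})$ and $C^1(\T^n,\mathcal L(\cH^{s'}))$. Consequently
\begin{equation}\label{bounded}
\|U_\ell^{\pm1}\|_{K_\ell}+\|U_\ell^{\pm1}\|_{(s')}+[\zeta_\ell]_{K_\ell}+\|\zeta_\ell\|_{X^{s_*}}\le C,\qquad\|B_\ell\|\le CK_0^{-\kappa/2}.
\end{equation}
We write $o(1)$ for quantities bounded by $C(\xi_*+K_0^{-1})$, with $C$ independent of $\xi_*$. They can be made as small as we wish. Uniformly in $\theta$,
\begin{equation}\label{close}
\|U_\ell^{\pm1}-\Theta^{\pm1}\|+\|(\partial_\theta U_\ell)Q_+\|+\|\zeta_\ell-\Theta\iota z\|_{X^1}=o(1).
\end{equation}

Let $\Pi_0=\Pi$. Let $\Pi_{\ell+1}$ be the set of $\omega\in\Pi_\ell$ that are nonresonant for $(N_\ell(\omega),K_\ell)$. We shall construct the objects of $({\rm H}_\ell)$ for every $\omega\in\Pi_\ell$.

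\subsection{The KAM Step.}
In Case II we need to invert $\cD+N_\ell$ on vectors. Assume $({\rm H}_\ell)$, and let $j\le\ell$ and $\omega\in\Pi_{j+1}$. Define
$$\cG_jf=\sum_{|k|\le L_j}(\omega\cdot k+N_\ell)^{-1}\hat f(k)e^{\ii k\cdot\theta}.$$
For $k=0$ the inverse is taken on the normal indices and extended by zero. If $f^{>L}$ denotes the part of $f$ with $|k|>L$, then
\begin{equation}\label{Ginv}
(\cD+N_\ell)\cG_jf=\cG_j(\cD+N_\ell)f=f-Q_0\hat f(0)-f^{>L_j}.
\end{equation}

\begin{lemma}\label{resolvent}
The operator $\cG_j$ is well defined and maps real odd vectors to real even ones. There is an integer $s_1=s_1(n,d)\ge s_0$ such that
$$\|\cG_jf\|_{X^{s_0}}\le K_0^\tau\|f\|_{X^{s_1}}.$$
If $j=\ell$, then also $[\cG_\ell f]_{2K_\ell}\le K_\ell^\tau[f]_{2K_\ell}$.
\end{lemma}
\begin{proof}
First let $\omega$ be nonresonant for a normal form $N$ at scale $K$, and let $t=\omega\cdot k$ with $|k|\le L$. Since $0$ is an eigenvalue of $H$ and $B^2=0$, condition (M2) gives $\|(t+N)^{-1}\|\le K^\tau$. For $k=0$ we use $\sigma H\ge M^{-1}$ instead.

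Let $(t+N)v=f$, and let $\phi\ge0$ be bounded and $1/K$-Lipschitz with $\phi(0)=0$. On the set $r_i\ge K$ we have $|t+\Lambda_i|\ge r_i^2/2$, and off this set $\phi(r_i)\le1$. From $(t+\Lambda)v=f-Zv$ and \eqref{size} we get
$$\|\mathbf 1_{R\ge K}Re^{\phi(R)}v\|\le2\|e^{\phi(R)}f\|+2M\|e^{\phi(R)}v\|.$$
As $K\ge4M$, it follows that
\begin{equation}\label{res}
\|Re^{\phi(R)}v\|\le K^\tau\|e^{\phi(R)}f\|.
\end{equation}
By monotone convergence $\phi$ need not be bounded. The choice $\phi(r)=r/2K$ gives the last claim of the lemma.

Now fix $|k|\le L_j$, and let $j'\le j$ be the least index with $|k|\le L_{j'}$. Then $K_{j'}\le K_0\la k\ra^2$. Apply \eqref{res} to $N_{j'}$, with $\phi(r)=s_0\ln(1+r/(s_0K_{j'}))$. This bounds $R(t+N_{j'})^{-1}$ on $\cH^{s_0}$ by $K_{j'}^\tau$. By \eqref{sob}, $(N_\ell-N_{j'})R^{-1}$ has norm at most $2K_{j'}^{-\kappa/2}$ there. A Neumann series shows that $(t+N_\ell)^{-1}$ exists and has norm at most $(K_0\la k\ra)^{\tau_2}$ on $\cH^{s_0}$, for an integer $\tau_2=\tau_2(n,d)$. We take $s_1=2s_0+\tau_2$. The parity statement holds because $\cD+N_\ell$ is real and odd.
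\end{proof}

We may assume $s_*\ge2s_1$.

\begin{lemma}[Iterative lemma]\label{iterative}
If $({\rm H}_\ell)$ holds and $\omega\in\Pi_{\ell+1}$, then the construction can be continued so that $({\rm H}_{\ell+1})$ holds.
\end{lemma}
\begin{proof}
We drop the index $\ell$ and write $+$ for $\ell+1$.

\emph{Case I.} Apply Corollary \ref{reduce} and set
$$U_+=Ue^F,\qquad N_+=N+P^\natural,\qquad P_+=P'+U_+^{-1}(A_+-A)U_+.$$
By \eqref{dA1}, $|P_+|_{K^+}\le K^{\tau-2\kappa}\le(K^+)^{-\kappa}$, and \eqref{incr} holds. By \eqref{incr} and Lemma \ref{norms}(ii), the left side of \eqref{size} for $N_+$ at scale $K^+$ is at most $M/2+\sum_jK_j^{\tau-9\kappa/10}\le M$.

\emph{Case II, correction of the torus.} The vectors $f=U^{-1}\cE$ and $f_a=U^{-1}\sigma G_a\zeta$ are real and odd. They satisfy
$$[f]_K\le CK^{-\kappa},\qquad[f_a]_{2K}\le K^\tau,\qquad\|f_a\|_{X^{s_1}}\le C.$$
For $\eta,b\in\R^n$ put
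$$f_\eta=f+\sum_a\eta_af_a,\qquad v=\iota b-\cG_\ell f_\eta,\qquad\zeta^{\rm new}=\zeta+Uv,\qquad\xi^{\rm new}=\xi+\eta.$$
We choose $(\eta,b)$ to solve the linear system
\begin{equation}\label{finite}
\pi f_\eta+\pi B\iota b=0,\qquad\fn(U\iota b)-\fn(U\cG_\ell f_\eta)=0.
\end{equation}
By \eqref{close}, $(\pi f_a)_{a'}=z_{a'}(G_a)_{m^{a'}m^{a'}}+o(1)$ and $\fn U\iota=1+o(1)$. By \eqref{twist}, the two diagonal blocks of the system have bounded inverses. The off-diagonal blocks have norms at most $CK_0^{-\kappa/2}$ and $K_0^\tau$, by \eqref{bounded} and Lemma \ref{resolvent}. Their product is small. So \eqref{finite} is solvable, and
$$|\eta|+|b|+[v]_{2K}\le K^{\tau-\kappa}.$$
We take $(\zeta_{\ell+1},\xi_{\ell+1})=(\zeta^{\rm new},\xi^{\rm new})$. The second equation in \eqref{finite} says that $\fn\zeta^{\rm new}=z$. By oddness, the first says that $Q_0\hat f_\eta(0)+B\iota b=0$. Hence \eqref{conj} and \eqref{Ginv} give
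$$\cE_+=U\big(f_\eta^{>L}+Pv\big)+\sigma\sum_a\eta_aG_aUv+\e\sigma\big(g(\zeta^{\rm new})-g(\zeta)-g'(\zeta)Uv\big).$$
We have $[f_\eta^{>L}]_{4K}\le e^{-L/4K}[f_\eta]_{2K}$. Since $K'\ge CK$, Lemmas \ref{norms} and \ref{products} yield
$$[\cE_+]_{K'}\le K^{\tau-2\kappa},\qquad|A_+-A|_{K'}\le K^{\tau-\kappa}.$$

\emph{Case II, correction of the normal form.} Apply Corollary \ref{reduce} to $\tilde P=P+U^{-1}(A_+-A)U$. With $U_+=Ue^F$ and $\tilde N=N+\tilde P^\natural$ we obtain
$$U_+^{-1}(\cD+A_+)U_+=\cD+\tilde N+P',\qquad\|F\|_{K^+}\le K^{\tau-\kappa},\quad|P'|_{K^+}\le K^{\tau-2\kappa}.$$
The block $\tilde B=Q_0\tilde N$ need not vanish on odd vectors, but it nearly does. The vectors $v_a=U_+^{-1}\ii\partial_{\theta_a}\zeta^{\rm new}$ are real and odd. Differentiating $\cE_+$ in $\theta_a$, we find
$$(\cD+\tilde N+P')v_a=U_+^{-1}\ii\partial_{\theta_a}\cE_+.$$
Taking the mean and applying $Q_0$ gives $\|\tilde BQ_0\hat v_a(0)\|\le K^{\tau-2\kappa}$. The estimates just proved extend \eqref{close} to $U_+$ and $\zeta^{\rm new}$, so $\pi v_a=z_a\mathbf e_a+o(1)$. Thus the $Q_0\hat v_a(0)$ form a uniformly well conditioned basis of the constant odd tangential vectors.

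Let $J$ be the matrix that exchanges the two signs. We have shown that $B'=\tilde B(1-J)/2$ has norm at most $K^{\tau-2\kappa}$. It is admissible, because $J^\dagger=-J$ and $J\tilde B=-\tilde BJ$. Put
$$N_+=\tilde N-B',\qquad P_+=P'+B'.$$
The tangential block of $N_+$ vanishes on odd vectors, and \eqref{conj} and \eqref{incr} hold. The bound \eqref{size} follows as in Case I. The lower bound on $\sigma H_+$ follows from the one on $\sigma N_0$ and from \eqref{sob}.
\end{proof}

\subsection{Proof of Theorem \ref{KAM}.}
By Theorem \ref{measure} below, $\bigcap_\ell\Pi_\ell$ contains a Borel set $\Pi_\e$ with $\Meas(\Pi\setminus\Pi_\e)\le CK_0^{-1}$. Let $\omega\in\Pi_\e$. By \eqref{sob}, $U_\ell^{\pm1}$ and $Z_\ell R^{-1}$ converge in the norms $\|\cdot\|_{(s')}$, $s'\le s_*$. Their limits lie within $CK_0^{-\kappa/2}$ of their initial values. Moreover $P_\ell R^{-1}\to0$ in operator norm. Passing to the limit in \eqref{conj} gives
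$$(\cD U_\infty)+A_\infty U_\infty=U_\infty N_\infty\qquad\text{on }\cH^2.$$
So the substitution $U_\infty(\omega t)$ reduces $\ii\dot u=A_\infty(\omega t)u$ to $\ii\dot v=N_\infty v$. We take $c=1/4\kappa$. In Case I, $A_\infty=T+W+\e V$ and $U_\infty$ is unitary, which proves part (I).

In Case II, $(\zeta_\ell,\xi_\ell)$ converges in $X^{s_*}\times\R^n$ to a zero $(\zeta_\infty,\xi_\infty)$ of $\cE$. We have $X^{s_*}\subset C^p(\T^n,\cH^p)$, and $A_\infty$ is the linearization at $\zeta_\infty$. The limit $N_\infty=H+B$ has the properties in Theorem \ref{mainNLS}(ii). Condition (M2) with $a=b$ shows that $\omega$ has rationally independent components.

It remains to use $\xi$ as the parameter. Let $\ell\to\infty$ in \eqref{freq} and in Lemma \ref{lip} below. We see that $\chi(\omega)=\omega^0(\xi_\infty(\omega))-\omega$ has supremum and Lipschitz constant at most $CK_0^{-\kappa}$ on $\Pi_\e$. Extend $\chi$ to $\R^n$, coordinate by coordinate, with bounds of the same order. Then $\Phi=({\rm id}+\chi)^{-1}\circ\omega^0$ is a uniformly bi-Lipschitz map of $\Xi$ into $\Pi$. Put $\Xi_\e=\Phi^{-1}(\Pi_\e)$. Then $\Meas(\Xi\setminus\Xi_\e)\le CK_0^{-1}$, and $\xi_\infty(\Phi(\xi))=\xi$ for $\xi\in\Xi_\e$. The estimate in Theorem \ref{mainNLS}(i) follows from \eqref{incr}. \qed

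\section{Measure estimates}\label{S6}

\begin{Theorem}\label{measure}
The set $\Pi_\ell\setminus\Pi_{\ell+1}$ is contained in a Borel set of measure at most $C/L_\ell$.
\end{Theorem}

We begin with condition (M1), which involves only the unperturbed eigenvalues.

\begin{lemma}\label{summed}
For every $\nu$ and large $L$ there is a Borel set $\mathcal B_L\subset\R$, meeting each unit interval in measure at most $CL^{-n-1}$, such that for $t\notin\mathcal B_L$ and $|y(m)|_\infty\ge L^q$,
$$\sum_{m':\,\rho(m,m')\le L}\frac{w_{m'}^2}{|t+\lambda_m-\lambda_{m'}|}\le\frac1L.$$
\end{lemma}
\begin{proof}
Group the indices $m$ according to the powers of two $D_l$ with $D_l\le y_l(m)<2D_l$. Then $D=\max_lD_l\ge L^q/2$. If $\rho(m,m')\le L$, then
$$|m_l-m_l'|\le5L^2D_l,\qquad w_{m'}^2\le(2L)^d\prod_lD_l^{-\beta/d}.$$
For all $m$ in the group, the sum is therefore at most $(2L)^d\prod_lD_l^{-\beta/d}\,\Sigma(t)$, where
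$$\Sigma(t)=\sum_{j\in\Z^d,\ |j_l|\le5L^2D_l}|t+2\nu\cdot j|^{-1}.$$
Choose $l_0$ with $D_{l_0}=D$. The poles of $\Sigma$, counted with multiplicity, form at most
$$\mathsf J=(11L^2)^{d-1}D^{-1}\prod_lD_l\le D^{2d}$$
arithmetic progressions, each of step $2\nu_{l_0}$ and with at most $D^2$ terms.

From a unit interval remove the points within $D^{-2d-1}$ of a pole. They have measure at most $C/D$. The integral of $\Sigma$ over the rest of the interval is at most $C\mathsf J\ln D$. By Chebyshev's inequality, $\Sigma\le\mathsf JD^{\delta/2}$ outside a set of measure $CD^{-\delta/2}\ln D$. Outside that set our sum is at most
$$CL^{3d}D^{-1+\delta/2}\prod_lD_l^{1-\beta/d}\le CL^{3d}D^{-\delta/2}\le1/L,$$
since $d-\beta=1-\delta$ and $q\delta/2\ge3d+2$. There are at most $C(\ln D)^{d-1}$ groups with a given $D$. The total measure removed is at most $CL^{-q\delta/4}\le CL^{-n-1}$.
\end{proof}

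For (M2) we compare the constructions at two points $\omega,\omega'\in\Pi_\ell$. We drop the index $\ell$. In the rest of this section a prime marks objects attached to $\omega'$, and $\Delta\omega=\omega-\omega'$, $\Delta\xi=\xi-\xi'$, $\Delta\zeta=\zeta-\zeta'$.

\begin{lemma}\label{lip}
In Case II,
$$|\e|\,\|\Delta\zeta\|_{X^{s_0}}\le K_0^{-\kappa}|\Delta\omega|+K^{-\kappa/5},\qquad|\Delta\xi|\le3|\Delta\omega|+CK^{-\kappa/5}.$$
\end{lemma}
\begin{proof}
Pair the $+$ component of $\hat\cE(-\mathbf e_a)$ with $\varphi_a(\xi)$. By \eqref{close}, $\la\hat\zeta_+(-\mathbf e_a),\varphi_a(\xi)\ra\ge1/2$. We obtain
\begin{equation}\label{freq}
\omega^0_a(\xi)-\omega_a=-\e\frac{\la\widehat{g(\zeta)}_+(-\mathbf e_a),\varphi_a(\xi)\ra}{\la\hat\zeta_+(-\mathbf e_a),\varphi_a(\xi)\ra}+O(K^{-\kappa}).
\end{equation}
The quotient is bounded and Lipschitz in $(\zeta,\xi)\in X^{s_0}\times\R^n$ on the set where we use it. Since $\omega^0-{\rm id}$ is $\frac12$-Lipschitz,
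\begin{equation}\label{dxi}
|\Delta\xi|\le\tfrac52|\Delta\omega|+C|\e|\,\|\Delta\zeta\|_{X^{s_0}}+CK^{-\kappa}.
\end{equation}
So it suffices to prove the first claim. For $\ell=0$ it is trivial, because $|\e|=K_0^{-2\kappa}$.

Let $\ell\ge1$ and $v=U^{-1}\Delta\zeta$. We have
$$(\cD+A)\Delta\zeta=\cE-\cE'-\cD_{\Delta\omega}\zeta'-\sigma\sum_a\Delta\xi_aG_a\zeta'-\e\sigma\mathcal Q,$$
where $\mathcal Q$ is the Taylor remainder of $g$. By the algebra property, interpolation and \eqref{bounded},
$$\|\mathcal Q\|_{X^{s_1}}\le C\|\Delta\zeta\|_{X^{s_1}}^2\le C\|\Delta\zeta\|_{X^0}\|\Delta\zeta\|_{X^{2s_1}}\le C\|\Delta\zeta\|_{X^{s_0}}.$$
Using \eqref{conj} and Lemma \ref{norms}, we get
$$\|(\cD+N)v\|_{X^{s_1}}\le C\big(|\Delta\omega|+|\Delta\xi|+|\e|\,\|\Delta\zeta\|_{X^{s_0}}\big)+K^{\tau-\kappa}.$$
As $v$ is real and even, \eqref{Ginv} gives, for some $b\in\R^n$,
$$v=\iota b+\cG_{\ell-1}(\cD+N)v+v^{>L_{\ell-1}}.$$
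Since $L_{\ell-1}=K^{5/6}$, the last term has $X^{s_0}$ norm at most $CK^{-5(s_*-s_0)/6}$, and $5s_*/6=5\kappa/24>\kappa/5$. From $\fn(Uv)=0$ and $\fn U\iota=1+o(1)$ we get $|b|\le C\|v-\iota b\|_{X^0}$. Lemma \ref{resolvent} now yields
$$\|\Delta\zeta\|_{X^{s_0}}\le K_0^\tau\big(|\Delta\omega|+|\Delta\xi|+|\e|\,\|\Delta\zeta\|_{X^{s_0}}\big)+K^{-\kappa/5}.$$
Insert \eqref{dxi}, absorb the terms containing $K_0^\tau|\e|$, and multiply by $|\e|$.
\end{proof}

From now on $\mu_1\le\mu_2\le\dots$ denote the eigenvalues of $H$ on the range of $Q_+$. In Case II, oddness shows that the eigenvalues of $H$ are the numbers $\pm\mu_a$ and $\mu_0:=0$.

\begin{Proposition}\label{eigenlip}
If $|\mu_a|,|\mu_a'|\le L^{3q}$, then $|\mu_a-\mu_a'|\le\frac14|\Delta\omega|+L^{-\tau_1}$.
\end{Proposition}
\begin{proof}
Let $Y=1$ in Case I and $Y=1-\sum_b\Delta\xi_bS_b$ in Case II. Put $X=U^{-1}YU'$. This operator is uniformly bounded on $\cH^1$ and $\cH^2$, and $\|X-1\|=o(1)$ by \eqref{close}. The two identities \eqref{conj} give
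\begin{equation}\label{compare}
(\cD_\omega X)+NX-XN'=XP'-PX+U^{-1}(AY-YA')U'+U^{-1}Y(\cD_{\Delta\omega}U').
\end{equation}
We multiply by $Q_+$ on both sides and take the mean in $\theta$. The term $\cD_\omega X$ drops out. The left side becomes $H\bar X-\bar XH'$, where $\bar X=Q_+\hat X(0)Q_+$.

On the right, $\|(XP'-PX)R^{-1}\|\le K^{\tau-\kappa}$. The last term contributes $o(1)|\Delta\omega|$ by \eqref{close}. In Case I the middle term vanishes, since $A=A'$. In Case II we write $AY-YA'=(A-A')Y+[A',Y]$ and use (B3). In operator norm,
$$AY-YA'=\sigma\sum_b\Delta\xi_b(Q^b+E_b)+o(1)|\Delta\xi|+O\big(|\e|\,\|\Delta\zeta\|_{X^{s_0}}\big).$$
By \eqref{close}, $\|Q_+U^{-1}\sigma Q^b\|=o(1)$. Also $\|\sum_b\Delta\xi_bE_b\|\le|\Delta\xi|/100$. With Lemma \ref{lip} we conclude, in both cases, that
$$\|(H\bar X-\bar XH')v\|\le\tfrac18|\Delta\omega|\,\|v\|+K^{\tau-\kappa/5}\|Rv\|.$$
If $v$ is a unit vector in the span of the first $a$ eigenvectors of $H'$, then \eqref{size} gives
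$$\|Rv\|^2-M\|Rv\|\le1+\la H'v,v\ra\le1+L^{3q},$$
so $\|Rv\|\le K^\tau$. Lemma \ref{kahan} now gives $\mu_a-\mu_a'\le\frac14|\Delta\omega|+K^{\tau-\kappa/5}$. The last term is at most $L^{-\tau_1}$. Exchanging $\omega$ and $\omega'$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
For $k\ne0$, Lemma \ref{summed} and Fubini's theorem show that $\{\omega\in\Pi:\omega\cdot k\in\mathcal B_L\}$ has measure at most $CL^{-n-1}$. Summing over $|k|\le L$, we see that (M1) fails on a set of measure at most $C/L$.

If (M2) fails at $\omega\in\Pi_\ell$, then $\omega$ lies in one of the sets
$$\big\{\omega\in\Pi_\ell:\ |\mu_a|,|\mu_b|\le L^{3q},\ |\omega\cdot k\pm\mu_a\pm\mu_b|<L^{-\tau_1}\big\},$$
with $0<|k|\le L$ and fixed signs. By Lemma \ref{eigen}, only $a,b\le CL^{3qd}$ occur. By Proposition \ref{eigenlip}, any two points of such a set satisfy
$$|k\cdot\Delta\omega|\le\tfrac12|\Delta\omega|+4L^{-\tau_1}.$$
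The same inequality holds on its closure. Hence the closure meets each line parallel to $k$ in a set of diameter at most $8L^{-\tau_1}$, and so has measure at most $CL^{-\tau_1}$. The union of the closures has measure at most $CL^{n+6qd-\tau_1}=C/L$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{norms}]
(i) The product bounds follow from the triangle inequalities for $|k|$ and $\dist$. For example, for constant matrices,
$$|(FA)_{ij}|e^{\dist(i,j)/K}\le|A|_K\,w_j\sum_{i'}|F_{ii'}|w_{i'}e^{\dist(i,i')/K}\le\|F\|_K|A|_K\,w_iw_j.$$
The other bounds follow from Schur's test with the vector $(w_i)$, because $|r_i-r_j|\le\dist(i,j)$.

(ii) It suffices to bound $\sum_jw_j^2(r_i^{-1}+r_j^{-1})e^{-\dist(i,j)/2K}$. We have $r_i^{-1}\le(1+\dist(i,j))r_j^{-1}$. By \eqref{cube} and the definition of $\dist$, the sum is at most
$$CK\sum_{\mathbf c}\Big(e^{-|\mathbf c-y(i)|_\infty/4K}+e^{-|\mathbf c|_\infty^{1/q}/4K}\Big)\le CK^{dq+1}.$$
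For vectors, write $Av=(AR^{-1})Rv$ and use $[Rv]_{2K}\le CK[v]_K$.

(iii) Use Schur's test again, together with $(1+x)^s\le C_sK^se^{x/K}$ and
$$|k+k'|+r_i\le\big(1+|k|+\dist(i,j)\big)(|k'|+r_j).\qedhere$$
\end{proof}

The last lemma is a version for unbounded operators of a matrix inequality that goes back to Kahan \cite{Kah}; see also \cite{BDK}.

\begin{lemma}\label{kahan}
Let $H,H'$ be self-adjoint and bounded below, with compact resolvents and a common domain. Let $\mu_1\le\mu_2\le\dots$ and $\mu_1'\le\mu_2'\le\dots$ be their eigenvalues. Suppose that $X$ preserves the domain and $\|X-1\|\le1/2$. If $\mathsf P'$ is the projection on the first $a$ eigenvectors of $H'$, then
$$\mu_a-\mu_a'\le2\|(HX-XH')\mathsf P'\|.$$
\end{lemma}
\begin{proof}
Assume $\mu_a>\mu_a'$, and let $\mathsf P$ be the projection on the eigenvectors of $H$ of index at least $a$. Its kernel has dimension $a-1$. So some unit vector $v$ in the range of $\mathsf P'$ satisfies $\mathsf PXv=Xv$, and therefore $\|\mathsf PX\mathsf P'\|\ge1/2$. On the other hand,
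$$\mathsf PX\mathsf P'=\int_0^\infty e^{-tH}\mathsf P(HX-XH')\mathsf P'e^{tH'}dt,$$
and the right side has norm at most $\|(HX-XH')\mathsf P'\|/(\mu_a-\mu_a')$.
\end{proof}

\end{document}
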